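# VANISHING CYCLES AND LOG CANONICAL SINGULARITIES IN FAMILIES

Claude

*Autonomous unpublished manuscript*

**Abstract.** The defect of a function on a singular variety is an Euler characteristic of vanishing cycles. We study what the absence of vanishing cycles means analytically. Let $f$ be a holomorphic function on a normal complex space. We prove that if $f$ is topologically trivial, or only locally acyclic, and the space is log canonical away from the special fibre, then the special fibre is normal and log canonical, and the family is locally stable. Log terminal and Gorenstein canonical singularities are preserved as well, and the Cartier index does not jump. The dimension is arbitrary, the singularities need not be isolated, and no analytic hypothesis is made on the special fibre. We deduce that log canonical thresholds on singular spaces are constant when the Euler obstructions of the functions are constant, and that a normal space with acyclic complex links is Gorenstein, terminal and smooth in codimension three. We also answer a question of Fernández de Bobadilla and Kollár on non-normal surfaces.

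## 0. INTRODUCTION.

The starting point of this work is [BMPS], where Brasselet, Massey, Parameswaran and Seade attach to a function $f$ on a singular germ $(X,0)$ its defect
$$D_{f,X}(0)=Eu_X(0)-\sum_i\chi(V_i\cap F)\cdot Eu_X(V_i)=-\chi(\phi_f\mathbf A^\bullet)_0 .$$
Here $F$ is the Milnor fibre, $\{V_i\}$ is a Whitney stratification, and $\mathbf A^\bullet$ is a characteristic complex. The defect extends the Milnor number to singular spaces. On a manifold, a function without vanishing cycles is a submersion ([Mi], [A]), so a topological condition has an analytic meaning. We look for a statement of this kind on singular spaces.

In general, even topological triviality says little. A topologically trivial family with normal total space and normal Gorenstein general fibres may have a non-normal special fibre (Remark 3.4). Our main result is that the singularities of the minimal model program do not behave in this way. Its simplest form is the following (Corollary 3.3).

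*Let $X$ be normal, and let $f:X\to\mathbb C$ be topologically trivial near each point of $X_0=f^{-1}(0)$. Suppose that $X\setminus X_0$ is log canonical and that $rK_X$ is Cartier there. Then $rK_X$ is Cartier on $X$, the pair $(X,X_0)$ is log canonical, and $X_0$ is normal and log canonical. If $X\setminus X_0$ is log terminal, so is $X_0$.*

This is a topological criterion for local stability in the sense of [Ko2]. Theorem 3.1 allows a boundary divisor, and asks only that certain vanishing cycles be zero. For Gorenstein canonical singularities, the condition is that the Milnor fibres have the integral homology of a point.

The closest earlier results put restrictions on the ambient space, the dimension, or the special fibre. Varchenko [V2] proved that the log canonical threshold is constant in $\mu$-constant families of isolated hypersurface singularities. Laufer [La] constructed simultaneous resolutions for topologically constant families of normal Gorenstein surfaces. Kerr, Laza and Saito [KLS, Proposition 2.8] give a Hodge-theoretic criterion for a special fibre to have rational singularities, assuming that it is Du Bois. Fernández de Bobadilla and Kollár [FK, Proposition 15], with an argument of Némethi, show that a *normal* surface singularity with an acyclic Milnor fibre is smooth. They leave open the case of isolated non-normal singularities [FK, Remark 16], which we settle in Corollary 5.2. Our hypotheses are local; global homological triviality does not force the vanishing cycles to be zero [CKSW].

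The main difficulty is that $K_X$ is not known to be $\mathbb Q$-Cartier along $X_0$, and $X$ is not known to be Cohen–Macaulay. In sections 1 and 2 we show that $K_X$ nevertheless has a numerical pull-back to a resolution, up to a line bundle that is trivial on the exceptional fibre. This defines a threshold $c$. If $c<1$, we construct in section 3 a multivalued volume form whose leading term is concentrated on that fibre. In section 4 we estimate its periods in two incompatible ways. The lower bound is Varchenko's argument [V1], and the upper bound comes from the absence of vanishing cycles. Sections 5 and 6 contain the applications to complex links and to the Euler obstruction of a function.

One natural question is not settled here. If the general fibre is smooth and the Milnor fibres are acyclic, must $X_0$ be smooth? We prove this only for $\dim X_0\le2$. In higher dimensions we prove that $X_0$ is Gorenstein, canonical and smooth in codimension two.

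## 1. THE EULER CONDITION AND LOCAL ACYCLICITY.

Throughout, $X$ is a normal complex space of pure dimension $n+1$, and $f:X\to\mathbb C$ is holomorphic and constant on no component. We write $X_t=f^{-1}(t)$ and $i:X_0\to X$. For $x\in X_0$, we denote by $B$ the intersection of $X$ with a small open ball around $x$, and put $U=B\setminus\{x\}$. The Milnor fibre is $F_t=B\cap X_t$, for small $t\ne0$. The nearby and vanishing cycle functors are $\psi_f$ and $\phi_f$ [KS]. We use the terms lc, klt, plt, canonical and terminal as in [KM].

The constant function $1$ satisfies the local Euler condition of [BMPS] along $X_0$ when all Milnor fibres have Euler characteristic $1$. We need the corresponding condition on cohomology.

**DEFINITION 1.1.** Let $\Sigma\subset X$ be a nowhere dense closed analytic subset. We call $f$ *locally acyclic relative to* $\Sigma$ if:

(A) $\phi_f\mathbb Z_X=0$, that is, every Milnor fibre has the integral homology of a point;

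(B) $\phi_f(j_!\mathcal L)=\phi_f(Rj_*\mathcal L)=0$ for every open $\Omega\subset X$ and every rank one complex local system $\mathcal L$ of finite order on $\Omega\setminus\Sigma$, where $j:\Omega\setminus\Sigma\to\Omega$ is the inclusion.

If $\Sigma=\emptyset$, then (B) follows from (A). In general, (B) implies that no component of $\Sigma$ lies in $X_0$.

We call $(X,\Sigma)$ *topologically trivial* if each point of $X_0$ has a neighbourhood homeomorphic to a product $M\times\mathbb D$, with $\mathbb D$ a disc, in such a way that $f$ is the projection and $\Sigma$ is a product. Then $f$ is locally acyclic relative to $\Sigma$, because the complexes in (A) and (B) are locally pulled back from $M$.

If $\phi_f\mathcal G=0$, the two standard triangles [KS, §8.6] give
$$i^*\mathcal G\cong\psi_f\mathcal G\cong i^!\mathcal G[2].\tag{1}$$

**LEMMA 1.2.** *Assume* (A) *and $n\ge1$. Then $X_0$ is irreducible at each point $x$, and $H^1(U;\mathbb Z)=H^2(U;\mathbb Z)=0$.*

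**Proof.** By (1), the local cohomology groups satisfy $H^k_x(X;\mathbb Z)\cong H^{k-2}_x(X_0;\mathbb Z)$. For $k=2n+2$, their ranks count local irreducible components. Since $X$ is normal, $X_0$ is irreducible at $x$. Its punctured neighbourhood is therefore non-empty and connected, so $H^0_x(X_0)=H^1_x(X_0)=0$. Now take $k=2,3$. ∎

**1.3. Slicing.** Let $Z_1$ be a $k$-dimensional component of a closed analytic set $Z\subset X$. Choose a Whitney stratification adapted to $X_0$, $\Sigma$ and $Z$, and a local linear projection to $\mathbb C^k$ that is generically a local isomorphism on $Z_1$. Let $X'$ be its fibre through a general point $x\in Z_1$. Then $Z\cap X'=\{x\}$ near $x$.

By Bertini's theorem and generic flatness, $X'$ is normal, a given log resolution restricts to one of $X'$, and a given reflexive sheaf restricts to a reflexive sheaf. By Nakayama's lemma, a rank one reflexive sheaf is invertible at a point of $X'$ if and only if its restriction is. Thus the Cartier conditions and discrepancy conditions used below can be tested on $X'$.

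The stratification satisfies Thom's condition $a_f$ [BMM]. Hence $(X,\Sigma,f)$ is locally a topological product of the slice with a ball, and $X'$ inherits (A) and (B).

We also need two classical facts about forms of top degree.

**LEMMA 1.4.** *i) Let $G$ be a projective manifold, $C$ a simple normal crossing divisor, and $G'\to G\setminus C$ a finite unramified covering. Let $\theta\ne0$ be a holomorphic form of top degree on $G'$. Suppose that, locally along $C$, it is a bounded multiple of a generator of $\omega_G(C)$. Then $\theta$ has a non-zero period.*

*ii) Let $M$ be a reduced space of pure dimension $m$, and $\widetilde M\to M$ a resolution that is an isomorphism outside a nowhere dense analytic set $A\subset M$. A holomorphic $m$-form $\theta$ on $\widetilde M$ defines a class in $H^m(M,A;\mathbb C)$. Its value on a subanalytic cycle $\delta$ is $\int_{\delta\setminus A}\theta$.*

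**Proof.** i) The form $\theta$ has logarithmic poles on a normal crossing compactification of $G'$ that maps to $G$. Such forms inject into cohomology [De, 3.2.13–14].

ii) The form is closed, and it vanishes on the preimage $\widetilde A$ of $A$, which has complex dimension less than $m$. By Stokes' theorem, it gives a class in $H^m(\widetilde M,\widetilde A)=H^m(M,A)$. ∎

## 2. THE THRESHOLD OF A FUNCTION

Let $\Delta$ be an effective $\mathbb Q$-divisor supported in $\Sigma$, with no component in $X_0$ and with $r\Delta$ integral. In this section we fix $x\in X_0$ and assume:

(S) $n\ge1$, condition (A) holds, and on $U$ the divisor $r(K_X+\Delta)$ is Cartier and the pair $(X,\Delta+X_0)$ is lc.

Choose a projective resolution $\pi:Y\to B$ such that
$$\Xi=\pi^{-1}(X_0\cup\Sigma\cup\operatorname{Sing}X)$$
is a simple normal crossing divisor, $\pi$ is an isomorphism outside $\Xi$, and $\mathfrak m_x\mathcal O_Y=\mathcal O_Y(-P)$ for a divisor $P$. The fibre $E=\pi^{-1}(x)=P_{\rm red}$ is projective, and is a deformation retract of $Y$. Write
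$$Y_0=\operatorname{div}(f\circ\pi)=\sum_GN_G\,G,$$
where $G$ runs over the components of $\Xi$. We call $G$ *horizontal* if $N_G=0$.

**PROPOSITION-DEFINITION 2.1.** *There are a divisor $\Delta_Y=\sum d_GG$ with $r\Delta_Y$ integral, a line bundle $L$ on $Y$, and a line bundle $\mathcal N$ on $U$, such that:*

*i) over $U$, one has $K_Y+\Delta_Y=\pi^*(K_X+\Delta)$ and $L\cong\pi^*\mathcal N$;*

*ii) $L^r\cong\omega_Y^r(r\Delta_Y)$ and $c_1(L)=0$;*

*iii) $L|_E$ is trivial.*

*The* threshold *of $f$ at $x$, computed on $Y$, is*
$$c=\min_{G\subset E}\frac{1-d_G}{N_G}.$$

**Proof.** By Lemma 1.2, the map $\exp:H^1(U,\mathcal O)\to\operatorname{Pic}(U)$ is bijective. Write $\mathcal O_U(r(K_X+\Delta))=\exp(r\zeta)$, and set $\mathcal N=\exp\zeta$.

Condition i) determines $d_G$ for $G\not\subset E$. Consider the exact sequence
$$0\to H^1(Y;\mathbb Z)\to H^1(Y\setminus E;\mathbb Z)\to\bigoplus_{G\subset E}\mathbb Z\,G\xrightarrow{\ c_1\ }H^2(Y;\mathbb Z)\to H^2(Y\setminus E;\mathbb Z).$$
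The map $c_1$ is injective by the negativity lemma [KM, 3.39]. The Chern class of $\omega^r_Y(r\Delta_Y)$ vanishes on $Y\setminus E$, so there is a unique choice of the integers $rd_G$, for $G\subset E$, that makes it vanish on $Y$. Then $\omega_Y^r(r\Delta_Y)=\exp\xi$ for some $\xi\in H^1(Y,\mathcal O)$.

The sequence also gives $H^1(Y;\mathbb Z)=H^1(Y\setminus E;\mathbb Z)$. We may therefore choose $\xi$ so that $\xi=r\pi^*\zeta$ on $Y\setminus E$. The bundle $L=\exp(\xi/r)$ satisfies i) and ii). To obtain iii), we prove that $\xi|_E=0$.

Let $0\ne\alpha\in H^1(E;\mathbb C)=H^1(Y;\mathbb C)$. We claim that there is a flat family of connected projective nodal curves $C_\tau$ over a disc, mapping to $Y$, with the following properties. The curve $C_0$ maps to $E$, each $C_\tau$ with $\tau\ne0$ maps to a fibre of $\pi$ over $U$, and $\alpha$ is non-zero on $C_0$.

The class $\alpha$ is non-zero on $Y\setminus E$, and $H^1(U;\mathbb C)=0$. By the Leray sequence, $\alpha$ is non-zero on some fibre over $U$, however small $B$ is. Thus the support of $\alpha$, as a section of the constructible sheaf $R^1\pi_*\mathbb C$, contains the image of a non-constant disc $\mathbb D$ centred at $x$.

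A non-zero class in $H^1$ of a projective variety is non-zero on some curve, by the Lefschetz theorem and induction on the dimension. So over each point of $\mathbb D$, the class $\alpha$ is non-zero on some stable map. The relative moduli spaces of stable maps to $Y\times_B\mathbb D$ are countable in number and proper over $\mathbb D$. In each of them, the locus where $\alpha\ne0$ is closed and analytic. A component of one of these loci therefore maps onto $\mathbb D$. Take a disc in that component, centred over $x$ and not contracted to $x$. After a ramified covering, it carries the required family.

Finitely many such families give an injection $H^1(E;\mathbb C)\to\bigoplus H^1(C_0;\mathbb C)$ of mixed Hodge structures. Taking $\operatorname{Gr}^0_F$, we get an injection
$$H^1(E,\mathcal O)\to\bigoplus H^1(C_0,\mathcal O).$$
In each family, $\xi$ vanishes on $C_\tau$ for $\tau\ne0$, because it comes from $U$. The spaces $H^1(C_\tau,\mathcal O)$ form a vector bundle, so $\xi$ also vanishes on $C_0$. Hence $\xi|_E=0$. ∎

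At this stage $c$ could be negative. By (S), we have
$$d_G+N_G\le1\quad\text{for }G\not\subset E.\tag{2}$$

We shall lift sections from log canonical centres by means of Fujino's theorem [F1, Theorem 1.1(i)]. It says the following. Let $\Theta$ be a boundary on $Y$ with simple normal crossing support, and let $\mathcal M$ be a line bundle with $\mathcal M-(K_Y+\Theta)$ $\pi$-semiample. Then every associated subvariety of $R^q\pi_*\mathcal M$ is the image of $Y$, or of a component of an intersection of components of $\lfloor\Theta\rfloor$.

**LEMMA 2.2.** *Let $Q$ be a $\mathbb Q$-divisor supported on $Y_0$, with $-Q$ $\pi$-semiample. Suppose that all coefficients of $\Delta'=\Delta_Y+Q$ are at most $1$. Write the part with coefficient $1$ as $T+H$, with $T\subset Y_0$ and $H$ horizontal, and put $D=T+H-\lfloor\Delta'\rfloor$. Then*
$$\pi_*L(D)\to\pi_*\big(L(D)|_T\big)$$
*is surjective. If $T\subset E$, then near $E$ there is a section of $L(D)$ that vanishes identically on no component of $T$.*

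**Proof.** By 2.1 ii),
$$L(D-T)-(K_Y+H+\{\Delta'\})\sim_{\mathbb Q}-Q.$$
Since $\Xi$ has normal crossings, no component of an intersection of horizontal divisors lies in $Y_0$. By Fujino's theorem, $R^1\pi_*L(D-T)$ has no non-zero section supported in $X_0$. The connecting map from $\pi_*(L(D)|_T)$ is therefore zero.

The divisor $D$ is effective and has no component in common with $T$. If $T\subset E$, then $L|_T$ is trivial by 2.1 iii). We lift the product of a trivializing section with the canonical section of $\mathcal O(D)|_T$. ∎

The next statement is of a familiar kind. See [BFFU] for numerically log terminal singularities, and [Ko1] for related results on local Picard groups.

**PROPOSITION 2.3.** *If $c\ge1$, then $L$ is trivial near $E$, the divisor $r(K_X+\Delta)$ is Cartier at $x$, and $(X,\Delta+X_0)$ is lc at $x$.*

**Proof.** By (2) and the hypothesis, $d_G+N_G\le1$ for all $G$. Choose $\lambda>0$ maximal such that the coefficients of $\Delta_Y+\lambda P$ are at most $1$. Apply Lemma 2.2 with $Q=\lambda P$. Here $\emptyset\ne T\subset E$, and $D$ is exceptional because $\Delta$ is effective.

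We obtain a meromorphic section of $L$ whose divisor $Z$ satisfies $\pi_*Z\ge0$ and contains no component of $T$. Since $c_1(L)=0$, the negativity lemma shows that $Z\ge0$, and that its support either contains $E$ or misses it. So it misses $E$, and $L$ is trivial near $E$.

By 2.1 ii), $r(K_X+\Delta)$ is principal at $x$, and $\Delta_Y$ is its crepant pull-back. The inequalities $d_G+N_G\le1$ now say that $(X,\Delta+X_0)$ is lc. ∎

## 3. THE THEOREM

**THEOREM 3.1.** *Let $X$ be normal, and let $f$ be locally acyclic relative to $\Sigma$. Assume that $X\setminus(\Sigma\cup X_0)$ is Gorenstein and canonical, for instance smooth. Let $\Delta$ be an effective $\mathbb Q$-divisor supported in $\Sigma$. Suppose that on $X\setminus X_0$ the divisor $r(K_X+\Delta)$ is Cartier and $(X,\Delta)$ is lc. Then:*

*i) $r(K_X+\Delta)$ is Cartier on $X$, and $(X,\Delta+X_0)$ is lc;*

*ii) $X_0$ is reduced and normal, and $(X_0,\Delta|_{X_0})$ is lc;*

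*iii) if $(X,\Delta)$ is klt on $X\setminus X_0$, then $(X,\Delta+X_0)$ is plt and $(X_0,\Delta|_{X_0})$ is klt.*

*In particular, if $\phi_f\mathbb Z_X=0$ and $X\setminus X_0$ is Gorenstein and canonical, then so are $X$ and $X_0$.*

The proof rests on Lemma 3.2, for which we return to the situation of section 2. Let $s\ne0$ be a meromorphic section of $L$, holomorphic outside $\Xi$. By 2.1 ii), $s^r$ is a meromorphic $r$-canonical form. Let $\eta$ be its multivalued $r$-th root, and put
$$e_G=1-d_G+\operatorname{ord}_G(s).$$
In coordinates where $\Xi=\{y_0\cdots y_k=0\}$, we have
$$\eta=h\,y_0^{e_0}\cdots y_k^{e_k}\,\frac{dy_0}{y_0}\wedge\dots\wedge\frac{dy_k}{y_k}\wedge dz,\tag{3}$$
where $h$ is holomorphic and $dz$ is the product of the remaining coordinate differentials.

For $b\in\mathbb Q$, we call $s$ *$b$-admissible* if:

- $e_G\ge bN_G$ for all $G$, with equality for some $G\subset E$;
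- $e_G>0$ for each horizontal $G$ with $d_G<1$.

**LEMMA 3.2.** *Assume* (S). *Suppose that $f$ is locally acyclic relative to $\Sigma$, and that $U\setminus\Sigma$ is Gorenstein and canonical. Suppose also that either $x\in\Sigma$, or $\Sigma=\emptyset$ and $r=1$. If $s$ is $b$-admissible, then:*

*i) $d_G=1$ for some horizontal $G$;*

*ii) if $x\in\Sigma$, then $e_G=bN_G$ for some component $G$ of $Y_0$ not contained in $E$.*

**Proof of Theorem 3.1** (assuming Lemma 3.2). We first prove i), together with the plt assertion in the klt case. We run the argument twice. The first time, $\Sigma=\emptyset$, so that $\Delta=0$, we may take $r=1$, and we are in the klt case. The second time, $\Sigma$ is arbitrary, and we know from the first case that $X\setminus\Sigma$ is Gorenstein and canonical and satisfies the conclusions.

The set where the assertions fail is a closed analytic subset of $X_0$. Suppose that it is non-empty. By 1.3, we may assume that it is a single point $x$, which lies in $\Sigma$ in the second case. If $n=0$, then (A) makes $f$ a coordinate at $x$, and (B) gives $x\notin\Sigma$, so nothing fails. Thus $n\ge1$, and the hypotheses of section 2 and Lemma 3.2 hold.

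Suppose that $c<1$. Apply Lemma 2.2 with $Q=cY_0$, which is $\mathbb Q$-linearly trivial. The coefficients $d'_G=d_G+cN_G$ are at most $1$. By (2), they are less than $1$ on the components of $Y_0$ not contained in $E$. Hence $\emptyset\ne T\subset E$.

We obtain a meromorphic section $s$ of $L$ with $\operatorname{div}(s)\ge-D$, and of order zero along each component of $T$. Therefore $e_G\ge cN_G$ for all $G$, with equality on $T$, and
$$e_G-cN_G\ \ge\ 1-d'_G+\lfloor d'_G\rfloor\ >\ 0\qquad\text{whenever }d'_G<1.$$
So $s$ is $c$-admissible. This contradicts 3.2 i) if $\Sigma=\emptyset$, and 3.2 ii) if $x\in\Sigma$. Hence $c\ge1$, and Proposition 2.3 gives i) at $x$.

In the klt case, suppose that $c=1$. A trivializing section of $L$ is then $1$-admissible, which contradicts 3.2 i). So $c>1$. Since $X_0$ is irreducible at $x$, the pair $(X,\Delta+X_0)$ is plt there. Thus nothing fails at $x$, a contradiction.

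Next we prove that $X_0$ is normal; we may assume $n\ge1$. It is generically reduced by i). It has no embedded components because $X$ is normal, so it is reduced. At any $x\in X_0$, we can now apply Lemma 2.2 with $L$ trivial and $Q=Y_0$. The divisor $D$ is exceptional, and $T$ maps onto $X_0$. The surjection of the lemma factors as
$$\mathcal O_X=\pi_*\mathcal O_Y(D)\longrightarrow\mathcal O_{X_0}\hookrightarrow\pi_*\mathcal O_T\hookrightarrow\pi_*\mathcal O_T(D).$$
Hence $\mathcal O_{X_0}=\pi_*\mathcal O_T$.

By Lemma 1.2, the normalization of $X_0$ is a homeomorphism. A holomorphic function on the normalization is thus a continuous function on $X_0$ with analytic graph. Its pull-back to the normal crossing divisor $T$ is holomorphic, so it belongs to $\mathcal O_{X_0}$. Therefore $X_0$ is normal. The statements about $(X_0,\Delta|_{X_0})$ follow by adjunction. ∎

When $\Delta=0$, the homeomorphisms in a topological trivialization need not respect the singular locus.

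**COROLLARY 3.3.** *Let $X$ be normal, and let $f$ be topologically trivial near each point of $X_0$. If $X\setminus X_0$ is lc and $rK_X$ is Cartier there, then the conclusions of Theorem 3.1 hold with $\Delta=0$.*

**Proof.** Let $\Sigma$ be the complement of the largest open subset of $X$ that is a $\mathbb Z$-homology manifold. It is a closed union of Whitney strata, hence analytic, and every trivialization respects it. So it suffices to show that an lc homology manifold is Gorenstein and canonical.

By slicing, we may assume that this holds outside one point $y$ of a space of dimension $d\ge2$. A punctured neighbourhood $U$ of $y$ has the homology of $S^{2d-1}$. Thus $\operatorname{Pic}(U)=H^1(U,\mathcal O)$ is torsion-free, and the canonical sheaf has a generator $\eta$ at $y$.

If $y$ is not canonical, then on a log resolution $\eta$ has a simple pole along a divisor over $y$. By Lemma 1.4 i), its residue has a non-zero period. Hence $\eta$ has a non-zero period over the tube around that cycle. But $\eta$ is holomorphic on the resolution of $U$, so Lemma 1.4 ii) gives $H^d(U;\mathbb C)\ne0$, a contradiction. ∎

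**REMARK 3.4.** Normality of $X_0$ fails without log canonicity. Take a family of smooth curves $C_t$ of genus $3$, with only $C_0$ hyperelliptic. Give it a theta characteristic $\vartheta$ with $\vartheta_0=g^1_2$. Then $h^0(\vartheta_0)=2$, while $h^0(\vartheta_t)=0$ for $t\ne0$. Contracting the zero sections of the bundles $\vartheta_t^{-1}$ gives a topologically trivial family with normal total space and normal Gorenstein general fibres. The special fibre has no functions of degree one, whereas its normalization does.

Nor can (A) be replaced by the numerical Euler condition, or by acyclicity over $\mathbb Q$. Wahl [W, 5.9] constructs smoothings with $\mathbb Q$-acyclic Milnor fibre of surface singularities that are not lc.

## 4. PROOF OF LEMMA 3.2

Put $V=B\setminus\Sigma$. If $\Sigma=\emptyset$, let $p:V'\to V$ be the identity. Otherwise $V\subset U$, and 2.1 gives an isomorphism $\mathcal N^r\cong\omega_V^r$ on $V$. Its $r$-th roots form an unramified cyclic covering $p:V'\to V$. In both cases, $p_*\mathbb C$ is a sum of rank one local systems of finite order, and $\eta$ is single-valued on $V'$.

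For small $t>0$, the fibre $Y_t$ is smooth and transversal to $\Xi$. Put
$$V'_t=p^{-1}(F_t\setminus\Sigma),\qquad R_t=V'_t\setminus p^{-1}(\operatorname{Sing}X).$$
The Gelfand–Leray form $\theta_t=\eta/df$ is a holomorphic $n$-form on $R_t$. We first give a lower bound for its periods, following [V1].

**LEMMA 4.1.** *There is a continuous family of $n$-cycles $\gamma_t$ in $R_t$ such that $t^{1-b}\int_{\gamma_t}\theta_t$ has a non-zero limit as $t\to0^+$.*

**Proof.** Choose $G\subset E$ with $e_G=bN_G$, and write $N=N_G$. Let $G^\circ$ be the complement in $G$ of the other components of $\Xi$. Let $Y'$ be the normalization of a neighbourhood of $G^\circ$ in the covering obtained from $V'$ by adjoining $u=f^{1/rN}$.

Locally along $G^\circ$, we have $f=y^N$, and $Y'$ is a disjoint union of copies of the covering $y=w^r$. On each copy, $u$ is a constant multiple of $w$. So $Y'$ is smooth, $u$ is a submersion, and $G'=\{u=0\}$ is a finite unramified covering of $G^\circ$.

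By (3), the relative form $\theta=u^{rN(1-b)}\,\eta/df$ is locally a constant multiple of $h\,dz$. It is therefore holomorphic on $Y'$, and its restriction to $G'$ is not zero. Near a point of $G\setminus G^\circ$, with $G=\{y_0=0\}$, this restriction is a bounded multiple of
$$\prod_{l\ge1}y_l^{\,e_l-bN_l}\ \frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_k}{y_k}\wedge dz.$$
All the exponents are non-negative. By Lemma 1.4 i), there is a cycle $\gamma$ in $G'$ with $\int_\gamma\theta\ne0$. Move $\gamma$ to the nearby fibres $u=t^{1/rN}$, and let $\gamma_t$ be its image in $R_t$. ∎

These cycles collapse to $x$. Condition (B) allows us to move them a fixed distance away from $\Sigma$.

**LEMMA 4.2.** *Suppose that $x\in\Sigma$. There are a compact set $K\subset V$ and a subanalytic family of cycles $\delta_t$ in $p^{-1}(K\cap X_t)$, for small $t>0$, such that $\delta_t$ is homologous to $\gamma_t$ in $V'_t$ with complex coefficients.*

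**Proof.** Let $\mathcal G=Rj_*p_*\mathbb C$ and $B_0=B\cap X_0$. By (B) and (1), $\psi_f\mathcal G\cong i^!\mathcal G[2]$. Since $i^!$ commutes with $Rj_*$, this complex is the derived direct image of its restriction to $B_0\setminus\Sigma$.

For a small interval $I=(0,\tau)$, let $V'_I$ be the part of $V'$ lying over $I$. It is a trivial fibration over $I$, and
$$H^n(V'_I)\cong\mathbb H^n(B_0,\psi_f\mathcal G)\cong\mathbb H^n(B_0\setminus\Sigma,\psi_f\mathcal G).$$
By constructibility, the last group injects into $\mathbb H^n(K_0,\psi_f\mathcal G)$ for some compact subanalytic $K_0\subset B_0\setminus\Sigma$.

Let $K$ be a compact subanalytic neighbourhood of $K_0$ in $V$, and put $K'_I=p^{-1}(K)\cap V'_I$. The injection just obtained factors through $H^n(K'_I)$. Hence $H_n(K'_I)\to H_n(V'_I)$ is onto.

For small $\tau$, Hardt's theorem [vdD, Chapter 9] makes $K'_I\to I$ subanalytically trivial. Choose a subanalytic cycle in one fibre that represents the class of $\gamma_t$, and transport it. ∎

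**Proof of Lemma 3.2.** i) Suppose that $d_G<1$, and hence $e_G>0$, for all horizontal $G$. Let $M\to F_t$ be the normal finite branched covering that extends $V'_t$. Let $\Sigma'\subset A$ be the preimages in $M$ of $\Sigma\subset\Sigma\cup\operatorname{Sing}X$.

By (3), $\theta_t$ is locally square integrable on $Y_t$. It is therefore holomorphic on a resolution of $M$. By Lemma 1.4 ii), its class in $H^n(R_t)$ comes from $H^n(M,A)$, and hence from
$$H^n(M,\Sigma')=H^n(F_t,j_!p_*\mathbb C).$$
By (B) and (1), this group is the degree $n$ cohomology of the stalk of the sheaf $j_!p_*\mathbb C$ at $x$. It is zero because $n\ge1$. So $\theta_t$ is exact on $R_t$, which contradicts Lemma 4.1.

ii) Suppose that the assertion fails. Then there is $b'>b$ such that $e_G\ge b'N_G$ for all components $G$ of $Y_0$ not contained in $E$.

Since $V$ is Gorenstein and canonical, $e_G$ is a positive integer for every horizontal $G$ not lying over $\Sigma$. So $\theta_t$ is holomorphic on a resolution of $V'_t$. Lemmas 1.4 ii) and 4.2 give
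$$\int_{\gamma_t}\theta_t=\int_{\delta_t\cap R_t}\theta_t.$$

The compact set $\pi^{-1}(K)$ misses $\pi^{-1}(\Sigma)$, and in particular misses $E$. Cover its intersection with $Y_0$ by finitely many relatively compact charts in which $f=y_0^{N_0}\cdots y_k^{N_k}$, with all $N_l>0$ and $|y_l|\le1$. In such a chart,
$$\theta_t=a\,\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_k}{y_k}\wedge dz,\qquad|a|\le C\,t^{-1}\prod_l|y_l|^{e_l}\le C\,t^{b'-1}.$$

Use the real coordinates $\log|y_l|$, $\arg y_l$ for $l\ge1$, together with the real and imaginary parts of the $z$'s. On $Y_t$, each ranges over an interval of length $O(|\log t|)$. In these coordinates, the form multiplying $a$ has constant coefficients.

Project the part of $\delta_t\cap R_t$ lying over the chart to any $n$ of these coordinates. Outside a set of measure zero, the fibres are finite. Their cardinality is bounded independently of $t$, by uniform finiteness for globally subanalytic families [vdD, Chapter 3]; this applies because $|y_l|$ and $y_l/|y_l|$ are subanalytic. Consequently
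$$\int_{\delta_t\cap R_t}\theta_t=O\big(t^{b'-1}|\log t|^n\big).$$
Since $b'>b$, this contradicts Lemma 4.1. ∎

## 5. ACYCLIC MILNOR FIBRES AND COMPLEX LINKS

We now take $\Sigma=\emptyset$.

**COROLLARY 5.1.** *Let $X$ be normal. Suppose that $X_t$ is smooth for $t\ne0$, and that all Milnor fibres along $X_0$ are $\mathbb Z$-acyclic. Then $X_0$ is normal, Gorenstein and canonical, and its singular locus has codimension at least $3$ in $X_0$.*

**Proof.** Only the last assertion is not contained in Theorem 3.1. If it fails, slicing gives a singular Gorenstein canonical surface germ with an acyclic smoothing. Such a germ is a rational double point. It is a hypersurface singularity, so each of its smoothings has positive Milnor number [Mi]. ∎

**COROLLARY 5.2.** *Let $X$ be a normal threefold, and let $f:X\to\mathbb D$ be a proper $\mathbb Z$-homology fibre bundle with smooth general fibre. If $X_0$ has isolated singularities, normal or not, then $f$ is smooth along $X_0$.*

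**Proof.** The Milnor fibres are $\mathbb Z$-acyclic by [FK, Proposition 13]. Apply Corollary 5.1. ∎

In [BMPS], a characteristic complex is one whose characteristic cycle is the conormal variety of $X$. Up to a shift, the constant sheaf has this property when the complex links [GM] of all non-open strata have Euler characteristic $1$. Acyclicity of these links has much stronger consequences.

**THEOREM 5.3.** *Let $X$ be a normal space with a Whitney stratification. Suppose that the complex link of every non-open stratum has the integral homology of a point. Then $X$ is Gorenstein and terminal, and its singular locus has codimension at least $4$.*

**Proof.** The hypothesis passes to transversal slices. Let $l$ be a general linear form vanishing at a point $x$. At nearby points other than $x$, it is a stratified submersion. At $x$, it is either a stratified submersion or has a complex link as its Milnor fibre. So $\phi_l\mathbb Z_X=0$ near $x$.

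If $X$ is not Gorenstein and canonical, slice so that this fails only at $x$. Theorem 3.1, applied to $l$, gives a contradiction.

Next consider an exceptional divisor over $X$, and slice so that its centre is a point $x$. The pair $(X,\operatorname{div}l)$ is plt by Theorem 3.1, and $l$ vanishes along the divisor. Its discrepancy over $X$ is therefore positive. Thus $X$ is terminal.

Finally, if the singular locus has codimension at most $3$, slice to an isolated singularity of dimension at most $3$. By Corollary 5.1, the Cartier divisor $\{l=0\}$ is smooth. Hence the slice is smooth, a contradiction. ∎

Integral coefficients are needed here too. The cone over the Veronese surface has the $\mathbb Q$-acyclic complex link $\mathbb P^2\setminus\{\text{conic}\}$, and it is not Gorenstein.

## 6. EULER OBSTRUCTION AND THE LOG CANONICAL THRESHOLD

**PROPOSITION 6.1.** *In the situation of Theorem 3.1, let $Z$ be an effective Cartier divisor supported in $\Sigma$, and let $x\in X_0\cap Z$. Then*
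$$\operatorname{lct}_x(X_0,\Delta|_{X_0};Z|_{X_0})=\operatorname{lct}(F_t,\Delta|_{F_t};Z|_{F_t}).$$

**Proof.** Let $\lambda\in\mathbb Q$ be the threshold of $Z$ with respect to $(X,\Delta)$ on $B\setminus X_0$. It equals the right-hand side, since a log resolution restricts to one of $F_t$. Theorem 3.1, applied to $\Delta+\lambda Z$, shows that the left-hand side is at least $\lambda$. The opposite inequality is the known semicontinuity, which follows from inversion of adjunction ([Ka], [F2]). ∎

Thus log canonical thresholds are constant in topologically trivial families of pairs, even when the ambient spaces are singular and vary. For isolated singularities of functions, the invariants of [BMPS] give a numerical criterion.

**THEOREM 6.2.** *Let $(X,0)$ be an lc germ with a Whitney stratification $\{V_i\}$. Let $g_t:(X,0)\to(\mathbb C,0)$, $t\in\mathbb D$, be a holomorphic family such that $g_0$ has an isolated stratified singularity. Suppose that $Eu_{g_t,\overline V_i}(0)$ is independent of $t$ for every stratum of positive dimension. Then $\operatorname{lct}_0(X,g_t)$ is constant for small $t$.*

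**Proof.** By [BMPS, Corollary 5.4], $Eu_{g_t,\overline V_i}(0)$ is, up to sign, the intersection number over $0$ of the conormal variety of $V_i$ with the graph of $dg_t$. Local intersection numbers are positive, and their sum is conserved. So for small $t$, the function $g_t$ has no stratified critical point other than $0$ in a fixed small closed ball $\overline B$.

On $X\times\mathbb D$, take $f=t$, $g(y,t)=g_t(y)$ and
$$\Sigma=(\operatorname{Sing}X\times\mathbb D)\cup g^{-1}(0).$$
Condition (A) is clear. Since the complement of $\Sigma$ is smooth, Verdier duality reduces (B) to the statement for $j_!\mathcal L$.

Away from the origin, and along the boundary of the ball, $f$ is a stratified submersion near $t=0$. So $\phi_f(j_!\mathcal L)$ is supported at the origin. It is zero if the groups $H^*(\overline B\times\{t\},j_!\mathcal L)$ are locally constant in $t$.

Put $M_t=\overline B\cap\{|g_t|\le\rho\}$, with $|t|\ll\rho\ll1$. By Thom's isotopy lemma, the relative cohomology of $(\overline B,M_t)$ with coefficients in $j_!\mathcal L$ is locally constant in $t$. The map $g_t$ on $M_t$ is proper, and is a stratified fibration over the punctured disc. The direct image of $j_!\mathcal L$ is therefore locally constant on the punctured disc, with zero stalk at the centre. Such a complex has no cohomology, so $H^*(M_t,j_!\mathcal L)=0$. This proves (B).

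By Proposition 6.1, $\operatorname{lct}_0(X,g_0)$ equals the threshold of $g_t$ on the whole ball. At the zeros of $g_t$ other than $0$, the function is a stratified submersion, so its threshold there is $1$ by Corollary 3.3. Hence the threshold on the ball is $\operatorname{lct}_0(X,g_t)$. ∎

For $X=\mathbb C^d$, one has $Eu_{g,X}(0)=(-1)^d\mu(g)$, and Theorem 6.2 gives the constancy of the threshold proved by Varchenko [V2].
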